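# The exceptional zero conjecture for triple products of Hilbert modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Greenberg's exceptional zero formula for balanced triple products of nearly ordinary Hilbert modular forms. The totally real field, the prime $p$, the levels and the number of exceptional zeros are arbitrary, and the triple product need not be self-dual.

In Part 1 we construct three kinds of local sections for Garrett's integral and find the relations between their zeta integrals. In Part 2 we vary these sections in Hida families. This produces the cyclotomic $p$-adic $L$-function, and the local relations determine its leading term.

## 1. Introduction

A $p$-adic $L$-function interpolates complex $L$-values multiplied by a modified Euler factor at $p$. When this factor vanishes, the complex value is lost, and one tries to recover it from a derivative. For an elliptic curve $E/\mathbb Q$ with split multiplicative reduction and Tate period $q_E$, Mazur, Tate and Teitelbaum [MTT] predicted that
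$$L_p'(E,1)=\frac{\log_p q_E}{\operatorname{ord}_p q_E}\cdot\frac{L(E,1)}{\Omega_E}.$$
Greenberg and Stevens proved this in [GS]. Greenberg [Gr] and Benois [Be] then conjectured a formula for general motives, in which a zero of order $e$ is accompanied by an $\mathcal L$-invariant given by an $e\times e$ determinant.

Triple products are a basic test of this conjecture, since a single prime can contribute up to three zeros. In this article we prove it for balanced triple products of nearly ordinary Hilbert modular forms.

### 1.1. Set-up and main results

Fix a prime $p$, an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$, and a totally real field $F$ with adèle ring $\mathbb A$. Let $\pi_1,\pi_2,\pi_3$ be cuspidal automorphic representations of $\mathrm{GL}_2(\mathbb A)$. We suppose that at each real place $\tau$, $\pi_i$ is a discrete series of weight $k_{i\tau}\ge2$ and central character $x\mapsto x^{m_i}$, with $m_i\in\mathbb Z$. Put $\pi=\pi_1\otimes\pi_2\otimes\pi_3$, and let $\omega$ be the product of the three central characters. We always write $\{i,i',i''\}=\{1,2,3\}$.

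**Assumption 1.1.**

1. (Balanced weights.) We have $m_1+m_2+m_3=0$, and the integers $n_{i\tau}=(k_{i'\tau}+k_{i''\tau}-k_{i\tau}-2)/2$ are non-negative.
2. (Near ordinarity.) For $v\mid p$, $\pi_{i,v}$ is a quotient of an unnormalised induction $\operatorname{Ind}(\nu_i\otimes\mu_i)$ such that $a_i=\mu_i\prod_{\tau\mid v}\tau^{(m_i+k_{i\tau}-2)/2}$ takes unit values.

Let $V_i$ be the $p$-adic Galois representation with $L(V_i,z)=L(z+\frac12,\pi_i)$, and let $\varepsilon$ be the cyclotomic character. At $v\mid p$, $V_i$ is an extension of $b_i=\nu_i\prod_{\tau\mid v}\tau^{(m_i-k_{i\tau}+2)/2}$ by $\varepsilon a_i$. Put
$$V=V_1\otimes V_2\otimes V_3(-1),$$
so that $L(V,0)$ is the central value of the triple product $L$-function.

At $v\mid p$, set $\theta_0=\mu_1\mu_2\mu_3|\cdot|$ and $\theta_i=\nu_i\mu_{i'}\mu_{i''}$. The modified Euler factor of Coates and Perrin-Riou [Co] is
$$\mathcal E_v(\chi,z)=\prod_{i=0}^3\gamma(1+z,\chi_v\theta_i,\psi_v)^{-1}.$$
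Let $e_v$ be the order of vanishing of $\mathcal E_v(1,z)$ at $z=0$, and put
$$e=\sum_{v\mid p}e_v,\qquad \mathcal E^*=\lim_{z\to0}\prod_{v\mid p}\frac{\mathcal E_v(1,z)}{(1-q_v^{z})^{e_v}}.$$

Write $\ell=\log_p\circ N_{F_v/\mathbb Q_p}$, with $\log_pp=0$, and $o=\operatorname{ord}_v$. If $\pi_{i,v}$ is special, then $a_i=b_i$, and $V_i$ defines a class $Q_i\in H^1(F_v,\overline{\mathbb Q}_p(1))$. This class is non-crystalline [Sa]. It pairs with continuous homomorphisms $F_v^\times\to\overline{\mathbb Q}_p$, and we scale it so that $o(Q_i)=1$. Put $\mathcal L_{i,v}=\ell(Q_i)$. By Lemma 2.1, the following covers all places with $e_v>0$:
$$\mathcal L_v=\begin{cases}\mathcal L_{1,v}\mathcal L_{2,v}\mathcal L_{3,v}&\text{if all three }\pi_{i,v}\text{ are special, so }e_v=3,\\ \mathcal L_{i,v}^{\,e_v}&\text{if only }\pi_{i,v}\text{ is special, so }e_v\le2.\end{cases}$$
Greenberg's invariant is $\mathcal L(V)=\prod_{e_v>0}\mathcal L_v$ (see Remark 2.2).

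Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension of $F$. Fix a period $\Omega\in\mathbb C^\times$, into which we absorb the archimedean factors. The truth of the following statement does not depend on $\Omega$.

**Conjecture 1.2** (Coates–Perrin-Riou, Greenberg).

1. There is an element $L_p(V)\in\mathbb Z_p[[\Gamma]]\otimes\overline{\mathbb Q}_p$ whose value at each finite-order character $\chi$ of $\Gamma$ is
$$\prod_{v\mid p}\mathcal E_v(\chi,0)\cdot\frac{L^{(p)}(V\otimes\chi,0)}{\Omega}.$$
2. Its value $L_p(V,s)$ at $\langle\varepsilon\rangle^s$ satisfies
$$L_p(V,s)=\mathcal L(V)\cdot\mathcal E^*\cdot\frac{L^{(p)}(V,0)}{\Omega}\cdot s^e+O(s^{e+1}).$$

We recall the closest earlier work.

- For a single Hilbert modular form, the analogous formula is due to Mok [Mo], Spieß [Sp] and Barrera–Dimitrov–Jorza [BDJ].
- Böcherer and Panchishkin [BP] constructed cyclotomic $p$-adic triple product $L$-functions over $\mathbb Q$.
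- Hsieh and Yamana [HY] constructed a four-variable function over $\mathbb Q$, for square-free tame levels and trivial tame characters. They proved Conjecture 1.2 for triples of semistable elliptic curves over $\mathbb Q$, and they announce an extension of their construction to general level. Their proof of (2) takes place in the self-dual setting and uses the square-root $p$-adic $L$-function on the central line.

Our main result is the following.

**Theorem A.** *Under Assumption 1.1, both parts of Conjecture 1.2 hold.*

To our knowledge, part (2) is new for every $F\ne\mathbb Q$. Over $\mathbb Q$ it is new for general levels, weights and central characters. It includes places with $e_v=1$, which never occur when $\omega=1$.

The non-vanishing of $\mathcal L(V)$ is a separate conjecture, which we do not address. It is known for elliptic curves when $F_v=\mathbb Q_p$ [BDGP], which gives the following consequence.

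**Corollary B.** *Suppose that $p$ splits completely in $F$, and that the $\pi_i$ correspond to elliptic curves over $F$ with good ordinary or multiplicative reduction above $p$. Then $\operatorname{ord}_{s=0}L_p(V,s)\ge e$, with equality if and only if $L(V,0)\ne0$.*

### 1.2. Method of proof

We construct a multilinear form $\alpha^+$ with one argument for each exceptional zero, each argument being a combination of $\ell$ and $o$. Its value at $(o,\dots,o)$ is the complex $L$-value, and its value at $(\ell,\dots,\ell)$ is the coefficient of $s^e$. This way of organising an exceptional zero formula is used by Spieß [Sp] for $\mathrm{GL}_2$, and by Barrera Salazar, Graham and Williams [BGW] for $\mathrm{GL}_3$. Their forms come from $p$-arithmetic cohomology. Ours records the leading terms of improved $p$-adic $L$-functions, in the sense of [GS] and [HY].

It then suffices to prove an identity at each place $v$ separately. For this we apply the local intertwining operator at $v$ alone. The resulting Eisenstein series still vary $p$-adically, and they give a second system of improved functions, with form $\alpha^-$. Comparing $\alpha^+$ with $\alpha^-$ gives the identity when $e_v$ is odd. When $e_v=2$ we also need the derivative of the intertwining operator. Neither the global functional equation nor a square root is used.

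### 1.3. Structure of the paper

In §2 we classify the exceptional places, and §3 contains the local calculations. In §4 we recall Hida theory. In §5 we construct the $p$-adic $L$-functions and prove part (1). In §6 we attach multilinear forms to systems of improved functions, and in §7 we prove part (2).

### 1.4. Notation

Uniformisers correspond to geometric Frobenius elements. At a finite place we write $O,\mathfrak p,\varpi,q$ for the usual data. We let $\psi$ be the standard character of $\mathbb A/F$, with $\psi_\tau(x)=e^{2\pi\mathrm ix}$, and use self-dual measures. Let $\mathcal G=\mathrm{GL}_2^3$, with centre $\mathcal Z$ and upper triangular Borel subgroup $B$. Let $H\subset\mathcal G$ be the group of triples with equal determinants, embedded in $\mathrm{GSp}_6$ in the standard way. For $y=(y_1,y_2,y_3)$, put $a(y)=(\operatorname{diag}(y_i,1))_i$. For a scalar $y$, put $a(y)=a(y,y,y)$.

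# Part 1. Local theory

## 2. The exceptional places

Fix $v\mid p$ and drop it from the notation. For a character $\chi$ of $F_v^\times$, put $\theta_i^+=\chi\theta_i$ and $\theta_i^-=(\omega\chi)^{-1}\theta_i$. Then
$$\theta_i^+=\omega\chi^2\theta_i^-,\qquad \theta_i^+\theta_{i'}^-=\mu_{i''}/\nu_{i''}.\tag{2.1}$$
Let $C_v^\pm$ be the set of $i\in\{1,2,3\}$ such that $\theta_i^\pm=1$ when $\chi=1$.

**Lemma 2.1.** *The factor $\mathcal E_v(\chi,0)$ is finite for $\chi$ of finite order, and $e_v=|C_v^+|$. If $e_v>0$, then after renumbering we are in one of the following cases.*

- **(I)** *Only $\pi_1$ is special, $C_v^+=\{2\}$ and $C_v^-=\{3\}$.*
- **(II)** *Only $\pi_1$ is special, $C_v^\pm=\{2,3\}$ and $\omega=1$.*
- **(III)** *All $\pi_i$ are special, $C_v^\pm=\{1,2,3\}$ and $\omega=1$.*

*Proof.* The factor $\gamma(1+z,\theta)^{-1}$ has a simple zero at $z=0$ if $\theta=1$, a pole if $\theta=|\cdot|^{-1}$, and neither otherwise. By Assumption 1.1, $\theta_i(\varpi)$ has $p$-adic valuation $\le0$, and the inequality is strict for $i=0$. This gives the first assertions.

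Put $d_i=0$ if $\pi_i$ is special, that is if $\mu_i=\nu_i$, and $d_i=1$ otherwise. The $\pi_i$ are essentially tempered [Bl], so $\theta_i^\pm$ has complex absolute value $|\cdot|^{(d_i-d_{i'}-d_{i''})/2}$. Hence $i\in C_v^\pm$ forces $d_i=d_{i'}+d_{i''}$. So either all three representations are special, or exactly one is and its index is not $i$. The list now follows from (2.1). ∎

**Remark 2.2.** Let $V^+\subset V$ be the subrepresentation at $v$ with positive Hodge–Tate weights. The invariants of $V/V^+$ have a basis indexed by $C_v^-$. The largest quotient of $V^+$ on which Galois acts by $\varepsilon$ has a basis indexed by $C_v^+$. The extension between them is a matrix $Q$ of Kummer classes, with $Q_{ii}=0$ and $Q_{ii'}=Q_{i''}$. In all three cases $o(Q)$ is invertible, so Greenberg's invariant is given by the local formula $\det\ell(Q)/\det o(Q)=\mathcal L_v$. If one works with $\operatorname{Ind}_F^{\mathbb Q}V$ instead, powers of the residue degrees move from $\mathcal L(V)$ to $\mathcal E^*$, and the product is unchanged.

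## 3. Sections and zeta integrals

In this section we construct the local sections. The relations between them in Proposition 3.4 are the main input to §7. We work at a finite place until §3.5.

### 3.1. Fourier coefficients

In $\mathrm{GSp}_6$, put
$$m(A,c)=\begin{pmatrix}A&\\&c\,{}^tA^{-1}\end{pmatrix},\qquad n(X)=\begin{pmatrix}1&X\\&1\end{pmatrix},\qquad \mathbf w=\begin{pmatrix}&-1\\1&\end{pmatrix}.$$
Let $I(\chi)$ be the space of smooth functions with
$$f(m(A,c)n(X)g)=\omega(c^{-2}\det A)\,\chi(\delta)|\delta|\,f(g),\qquad \delta=c^{-3}(\det A)^2.$$

On symmetric $3\times3$ matrices $T$ we use the coordinates $t_i=T_{ii}$ and $x_i=2T_{i'i''}$. Put
$$D(T)=4\det T=x_1x_2x_3+4t_1t_2t_3-\textstyle\sum_i t_ix_i^2.$$
For non-singular $T$, let $\operatorname{sgn}(T)$ be $1$ if $T$ is isotropic and $-1$ otherwise, and put
$$W_T(f)=\int f(\mathbf wn(X))\,\psi(-\operatorname{tr}TX)\,dX.$$
This is entire in $\chi$, and equals the integral over any sufficiently large lattice [Ka]. A change of variables gives
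$$W_T(m(A,c)f)=\omega(c/\det A)\,\chi(\delta)^{-1}|\delta|\;W_{c^{-1}\,{}^t\!ATA}(f).\tag{3.1}$$

For a Schwartz function $\phi(T)$, let $f_\phi\in I(\chi)$ be the section supported on the big cell for which $X\mapsto f_\phi(\mathbf wn(X))$ has Fourier transform $\phi$. Thus $W_T(f_\phi)=\phi(T)$.

If $\chi$ is unitary, then restriction to the big cell embeds $I(\chi)$ in $L^2$, and $T\mapsto W_T(f)$ is the $L^2$ Fourier transform. In particular, *$f$ is then determined by the $W_T(f)$*.

**Theorem 3.1** (Sweet, Ikeda [Ik2]). *There is an intertwining operator $M:I(\omega^{-1}\chi^{-1})\to I(\chi)$, rational in $\chi(\varpi)$, such that*
$$W_T(Mf)=\operatorname{sgn}(T)\,(\omega\chi^2)(D(T))\,W_T(f).$$
*It is the normalised intertwining operator of* [Ch, §4], *multiplied by a monomial in $\chi(\varpi)$.*

By Plancherel's theorem, $M$ is an isometry at every unitary $\chi$ where it is defined. Hence it has no poles at unitary $\chi$.

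### 3.2. Zeta integrals

Let $\eta\in\mathrm{Sp}_6(\mathbb Z)$ have lower rows $(1,1,1;0,0,0)$, $(0,0,0;-1,1,0)$ and $(0,0,0;-1,0,1)$. It represents the open $H$-orbit on the Lagrangian Grassmannian. The stabiliser $H^0$ is generated by the scalars, the $a(y)$ with $y$ a scalar, and the group $N^0$ of upper unipotent triples whose entries sum to zero. For $W$ in the $\psi^{-1}$-Whittaker model of $\pi$, put
$$\Psi(f,W)=\int_{F_v^\times N^0\backslash H}f(\eta h)W(h)\,dh.$$

We use the following facts from [Ga, PSR, Ik1, Ra]; see also [Ch]. Write $L(\chi)=L(\frac12,\pi_1\times\pi_2\times\pi_3\otimes\chi)$.

- The integral is rational in $\chi(\varpi)$. If $|\chi|=|\cdot|^z$ with $z\ge0$, then it converges and $L(\chi)$ is finite.
- The ratio $\Psi(Mf,W)/L(\chi)$ equals $\Psi(f,W)/L(\omega^{-1}\chi^{-1})$ times a non-zero monomial in $\chi(\varpi)$.
- For unramified data with $W(1)=1$ and $f(1)=L(2,\omega\chi^2)L(2,\omega^2\chi^4)$, it equals $L(\chi)$.
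- The period over $H$ of the Siegel Eisenstein series against a cusp form in $\pi$ is the product of the local integrals.

We view $f\mapsto\Psi(f,-)$ as an $H$-equivariant map $\operatorname{pr}:I(\chi)\to\pi^\vee$.

### 3.3. Three kinds of sections

Suppose that each $\pi_i$ is a quotient of $\operatorname{Ind}(\nu_i\otimes\mu_i)$, and define $\theta_i^\pm$ and $\mathcal E_v$ as before. Then $\pi^\vee$ embeds in the dual induced representation. Evaluation at $1$ is a functional $j$ on $\pi^\vee$ satisfying
$$j(bu)=\prod_i\nu_i(a_i)^{-1}\mu_i(d_i)^{-1}|a_i/d_i|\cdot j(u)$$
for $b\in B$ with diagonal entries $(a_i,d_i)$. Let $\rho$ be the restriction of this character to $B(O)$, and put
$$Z(f)=j(\operatorname{pr}f).$$

For $r\in(F_v^\times)^3$, put $c=r_1r_2r_3$ and $h(r)=m(\operatorname{diag}(r),c)\in H$. Put $\phi^r(t,x)=\phi(r_i^2t_i/c,\,x_i/r_i)$.

**Lemma 3.2.**

1. *$Z(f_\phi)$ depends only on $\phi|_{t=0}$. If $\chi$ is unitary, then $Z(f)=0$ for any $f$ such that $W_T(f)=0$ for all $T$ with $t$ in some neighbourhood of $0$.*
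2. *We have $Z(f_{\phi^r})=\prod_i\theta_i^+(r_i)^{-1}Z(f_\phi)$ and $Z(Mf_{\phi^r})=\prod_i\theta_i^-(r_i)^{-1}Z(Mf_\phi)$.*

*Proof.* Averaging over a large compact group of upper unipotent triples does not change $Z$. It multiplies the Fourier transform by the characteristic function of a small neighbourhood of $t=0$. This proves (1).

By (3.1), $h(r)f_\phi=\chi(c)|c|^{-1}f_{\phi^r}$. On the other hand,
$$Z(h(r)f)=|c|^{-1}\prod_i\theta_i(r_i)^{-1}Z(f).\tag{3.2}$$
This gives the first formula in (2). The second follows on replacing $\chi$ by $\omega^{-1}\chi^{-1}$, since $M$ is equivariant. ∎

Suppose for a moment that $\omega=\chi=1$, and that $\phi$ vanishes at all anisotropic $T$. The section $Mf_\phi-f_\phi$ of $I(|\cdot|^z)$ has Fourier coefficients $(|D(T)|^{2z}-1)\phi(T)$, so it vanishes at $z=0$. Dividing by $-2z\log q$ and letting $z\to0$ gives a section $f^0_\phi\in I(1)$ with
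$$W_T(f^0_\phi)=\operatorname{ord}(D(T))\,\phi(T).$$

By Hensel's lemma, $T$ is isotropic if all $t_i$ lie in $\mathfrak p$ and some $x_i$ is a unit. This allows the last part of the following definition.

**Definition 3.3.** Let $J\subset\{1,2,3\}$ be such that $\theta_i^\pm$ is unramified for $i\in J$. Put
$$\phi_J^\pm(t,x)=\prod_{i}\mathbf 1_{\mathfrak p}(t_i)\prod_{i\in J}\mathbf 1_O(x_i)\prod_{i\notin J}\theta_i^\pm(x_i)\mathbf 1_{O^\times}(x_i).$$
Define $f_J^+=f_{\phi_J^+}$ and $f_J^-=Mf_{\phi_J^-}$ in $I(\chi)$. If $\omega=\chi=1$ and $1\notin J$, define $f_J^0=f^0_{\phi_J^+}$.

The section $f^+_\varnothing$ is the one used in [HY]. The diagonal torus of $H$ is generated by the scalars and the $h(r)$. So by (3.1), all these sections transform by $\rho$ under $B(O)\cap H$.

**Proposition 3.4.** *Let $\chi$ be unitary and $i\notin J$. Whenever the sections are defined, the following hold.*

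1. $Z(f_J^\pm)=(1-\theta_i^\pm(\varpi)^{-1})\,Z(f^\pm_{J\cup i})$.
2. $Z(f_\varnothing^+)=Z(f_\varnothing^-)$.
3. *If $\omega=\chi=1$ and $J\ne\{1,2,3\}$, then $f_J^+=f_J^-$.*
4. *We have $Z(f^0_\varnothing)=0$, and*
$$Z(f_J^0)=(1-\theta_i(\varpi)^{-1})\,Z(f^0_{J\cup i})-\theta_i(\varpi)^{-1}Z(f^+_{J\cup i}).$$
5. *Let $\chi=1$. If $\theta_2^+\theta_3^-=1$, then $Z(f_2^+)=-\theta_2(\varpi)Z(f_3^-)$. If $\omega=\theta_1=\theta_2=\theta_3=1$, then $Z(f^+_{123})=-Z(f^-_{123})$.*

*Proof.* Let $r$ have entry $\varpi$ in position $i$ and $1$ elsewhere. Near $t=0$ we have
$$\phi_J^\pm=\phi^\pm_{J\cup i}-(\phi^\pm_{J\cup i})^r.\tag{3.3}$$
So (1) follows from Lemma 3.2.

On the support of $\phi_\varnothing^-$ we have $\operatorname{sgn}(T)=1$, and $(\omega\chi^2)(D(T))=(\omega\chi^2)(x_1x_2x_3)$ for small $t$. By (2.1), $f_\varnothing^+$ and $f_\varnothing^-$ then have the same Fourier coefficients near $t=0$. This proves (2). In (3), all the Fourier coefficients agree.

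For (4), note that $D(T)$ is a unit on the support of $\phi_\varnothing^+$, so $f^0_\varnothing=0$. By (3.1),
$$h(r)f^0_\phi=|c|^{-1}\big(f^0_{\phi^r}-f_{\phi^r}\big).$$
So (3.2) gives $Z(f^0_{\phi^r})=\theta_i(\varpi)^{-1}\big(Z(f^0_\phi)+Z(f_\phi)\big)$. Now apply (3.3).

For (5), take $\chi=|\cdot|^z$ with $z$ imaginary, and put $u=\theta_2(\varpi)q^{-z}$. In the two cases, (1) and (2) give
$$(1-u^{-1})Z(f_2^+)=(1-u)Z(f_3^-),\qquad(1-q^z)^3Z(f_{123}^+)=(1-q^{-z})^3Z(f_{123}^-).$$
Divide and let $z\to0$. ∎

### 3.4. Computation of the Euler factor

The next formula is essentially that of [HY, §2]. We include a short proof.

**Proposition 3.5.** *There is a constant $c_v\ne0$ such that $Z(f_\varnothing^+)=c_v\mathcal E_v(\chi,0)$ for all unitary $\chi$ with $\chi(-1)=1$.*

*Proof.* By rationality, we may replace $\chi$ by $\chi|\cdot|^z$ with $\operatorname{Re}z\gg0$. Write $\sim$ for equality up to a non-zero constant independent of $\chi$ and of the integer $n$ below. A distribution on $F_v^3$ which is homogeneous in each variable, for given characters, is unique up to a scalar. So Lemma 3.2 gives
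$$Z(f_\phi)=\Theta\cdot\int\phi(0,x)\prod_i\theta_i^+(x_i)^{-1}\,d^\times x\tag{3.4}$$
for some $\Theta$, the Tate integral being defined by continuation. In particular $Z(f^+_\varnothing)\sim\Theta$.

To find $\Theta$, let $X_0$ be the matrix with all entries $1$, and let $n$ be large. Choose $\phi$ so that $f_\phi(\mathbf wn(X))$ is the characteristic function of $X_0+\mathfrak p^n\mathrm{Sym}_3(O)$. Then $\phi(0,x)\sim q^{-6n}\psi(-x_1-x_2-x_3)$ on a large lattice, and it vanishes elsewhere. By Tate's functional equation,
$$\int_{\mathfrak p^{-N}}\psi(-y)\theta(y)\,d^\times y=\gamma(0,\theta,\psi)^{-1}\qquad(N\gg0).\tag{3.5}$$
So the right side of (3.4) is $\sim\Theta q^{-6n}\prod_{i=1}^3\gamma(1,\chi\theta_i,\psi)$.

We now compute the left side. Let $K(n)\subset\mathcal G(O)$ be the principal congruence subgroup, and put $K_H=K(n)\cap H$. Using the $2\times2$ analogues of $n$ and $\mathbf w$, put $h_0=(n(-1)\mathbf w^{-1},\mathbf w^{-1},\mathbf w^{-1})$. Then $\eta h_0$ and $\mathbf wn(X_0)$ differ by an element of the Siegel parabolic of $\mathrm{Sp}_6(\mathbb Z)$. The group $B\cap K_H$ acts transitively on $X_0+\mathfrak p^n\mathrm{Sym}_3(O)$, so $h\mapsto f_\phi(\eta h)$ has support $H^0h_0K_H$. Also $f(\eta a(y)g)=\chi(y)|y|f(\eta g)$, and $a(y)$ has modulus $|y|^2$ on $N^0$. Hence, for $W$ fixed by $K(n)$,
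$$\Psi(f_\phi,W)\sim q^{-6n}\int_{F_v^\times}W(a(y)h_0)\,\chi(y)|y|^{-1}\,d^\times y.\tag{3.6}$$

Since $K(n)=(B\cap K(n))K_H$, averaging $\operatorname{pr}f_\phi$ over $K(n)$ does not change its image under $j$. On $K(n)$-fixed vectors, $j$ is represented by $\sim q^{3n}$ times the section of $\bigotimes_i\operatorname{Ind}(\nu_i\otimes\mu_i)$ which is supported on $BK(n)$ and equal to $1$ on $K(n)$. The Jacquet integral of this multiple satisfies
$$W(a(y)h_0)\sim\psi(y)\,\mu_1\mu_2\mu_3(y)\,|y|^3$$
for $y$ in the lattice dual to $\mathfrak p^n$, and vanishes elsewhere. By (3.5) and (3.6), $Z(f_\phi)\sim q^{-6n}\gamma(1,\chi\theta_0,\psi)^{-1}$. Comparing the two sides of (3.4) gives the result. ∎

The same calculation supplies test vectors away from $p$. Here $\pi$ is arbitrary and $\chi$ is unramified. Write $W_u$ for the $\psi$-Whittaker function of $u\in\pi^\vee$.

**Lemma 3.6.** *Let $z_0\in\mathbb C^\times$. There are $\phi$ and $y\in(F_v^\times)^3$ such that, for $f=f_\phi$ or $f=Mf_\phi$, the rational function*
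$$Z_v^*(\chi)=W_{\operatorname{pr}f}(a(y))/L(\chi)$$
*is finite and non-zero at $\chi(\varpi)=z_0$. We may assume that $\mathcal Z\cap H$ acts on $f$ by the central character of $\pi^\vee$. If $\pi$ is unramified and $z_0=1$, we may take $f=f_\phi$ with $\phi$ supported on non-singular matrices.*

*Proof.* The Kirillov model is faithful, so it suffices to make $\operatorname{pr}f/L(\chi)$ finite and non-zero. If $|z_0|\le1$, use (3.6), choosing $W$ so that $y\mapsto W(a(y)h_0)$ is the characteristic function of a small neighbourhood of $1$. If $|z_0|>1$, do this for $\omega^{-1}\chi^{-1}$ and apply $M$.

In the last case take $f_\varnothing^+$. Proposition 3.5 applies, and $\mathcal E_v(1,0)\ne0$ by temperedness.

Finally, $\mathcal Z\cap H$ is generated by the scalars and $\{\pm1\}^3$. Projecting $\phi$ to the relevant eigenspace of $\{\pm1\}^3$ does not change $\operatorname{pr}f$. ∎

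### 3.5. The real places

Fix $\tau$ and drop it from the notation. Here $\omega=\chi=1$, and $W_T$ is defined by continuation [Wa]. The following section plays the role of the holomorphic differential operators of [BS].

**Lemma 3.7.** *There are a $K$-finite $f\in I(1)$ and a homogeneous polynomial $P$ of degree $n_1+n_2+n_3$ with the following properties.*

1. *Under $H(\mathbb R)^+$, the vector $f$ is holomorphic of weight $(k_1,k_2,k_3)$.*
2. *For $h=(\operatorname{diag}(y_i^{1/2},y_i^{-1/2}))_i$, we have $W_T(hf)=\mathbf 1_{T>0}\,P(T)\prod_iy_i^{k_i/2}e^{-2\pi t_iy_i}$.*
3. *$\Psi(f,W)\ne0$ for the antiholomorphic vector $W$.*

*Proof.* For $g$ with lower blocks $(C,D)$ and similitude $c>0$, put $J=\mathrm iC+D$ and
$$f(g)=c^3\det(J)^{-2}\prod_i\big((J^{-1}\bar J)_{i'i''}\big)^{n_i}.$$
This extends uniquely to a $K$-finite vector of $I(1)$. Let $h\in\mathrm{SL}_2(\mathbb R)^3$ be upper triangular with positive diagonal, taking $(\mathrm i,\mathrm i,\mathrm i)$ to $z=\operatorname{diag}(z_i)$, and put $y_i=\operatorname{Im}z_i$. Since $k_i=2+n_{i'}+n_{i''}$, for $g\in\mathrm{Sp}_6(\mathbb R)$ we have
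$$f(gh)\sim\prod_iy_i^{k_i/2}\cdot\det(Cz+D)^{-2}\prod_i\big(((Cz+D)^{-1}C)_{i'i''}\big)^{n_i}.\tag{3.7}$$
This proves (1).

Siegel's formula gives $\int_{T>0}e^{2\pi\mathrm i\operatorname{tr}TZ}dT\sim\det(Z)^{-2}$. Differentiating, the corresponding integral of a homogeneous polynomial $P$ is $\det(Z)^{-2}P^\sharp(Z^{-1})$, with $P^\sharp$ homogeneous of the same degree. The map $P\mapsto P^\sharp$ is injective, hence bijective. Choose $P$ so that $P^\sharp$ is the multiple of a monomial occurring in (3.7) for $g=\mathbf wn(X)$. Fourier inversion then gives (2).

For $g=\eta$, the expression (3.7) becomes $\prod_iy_i^{k_i/2}(z_1+z_2+z_3)^{-m}$, where $m=2+\sum_i n_i$. With $Y=\sum_i y_i$, we get
$$\Psi(f,W)\sim\iint(b+\mathrm iY)^{-m}e^{-2\pi\mathrm ib-2\pi Y}\prod_iy_i^{k_i-2}\,db\,dy\sim\int e^{-4\pi Y}\prod_iy_i^{k_i-2}\,dy\ne0.\qquad∎$$

# Part 2. Families and $\mathcal L$-invariants

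## 4. Hida families

We now deform the $\pi_i$. The classical points we use keep the weights and central characters fixed, and only the nebentypus at $p$ varies.

### 4.1. The families

Let $\Delta_v\cong\mathbb Z_p$ be the image of $O_v^\times$ in $1+2p\mathbb Z_p$ under $\langle N_{F_v/\mathbb Q_p}\rangle$, and put $\Delta=\prod_{v\mid p}\Delta_v$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, which we enlarge when needed. Fix a sufficiently small principal tame level.

For a finite-order character $\kappa$ of $\Delta$, let $M_i(\kappa)$ be the space of holomorphic Hilbert modular forms of this tame level with the following properties:

- they have the weight and central character of $\pi_i^\vee$;
- they transform by $\nu_i^{-1}\kappa(a)\,\mu_i^{-1}\kappa^{-1}(d)$ under the integral upper triangular matrices at $p$ with diagonal $(a,d)$.

Hida's projector cuts out the finite-dimensional ordinary part, where the normalised operators $U_v$ have unit eigenvalues.

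**Theorem 4.1** (Hida [Hi1, Hi2]). *There is a finite $\mathcal O[[\Delta]]$-algebra $\mathbb T_i$, generated by the unramified operators $T_{\mathfrak l}$ and the normalised $U_v$, which acts on the ordinary cusp forms in every $M_i(\kappa)$. Its points above $\kappa$ are the eigensystems occurring there. It is étale over $\mathcal O[[\Delta]]$ at the point $x_0$ given by $\pi_i^\vee$.*

*Let $\mathbb I_i$ be the irreducible component through $x_0$. For $v\mid p$ there is a character $\kappa_{i,v}:F_v^\times\to\mathbb I_i^\times$, tautological on $O_v^\times$ and trivial at $x_0$, with the following properties.*

- *A point $P$ of $\mathbb I_i$ above a finite-order $\kappa$ gives a representation $\pi_{i,P}$ as in Assumption 1.1, whose characters at $v$ are the specialisations of $\mu_i\kappa_{i,v}$ and $\nu_i\kappa_{i,v}^{-1}$.*
- *Over the completed local ring at $x_0$, $V_i$ deforms to a representation which at $v$ is an extension of $b_i\kappa_{i,v}^{-1}$ by $\varepsilon a_i\kappa_{i,v}$.*

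The case of principal tame level reduces to that of level $U_1(\mathfrak N)$, by translating and by twisting with characters unramified at $p$.

Put $\mathcal X=\Gamma\times\Delta^3$ and $\mathfrak t=\operatorname{Hom}(\mathcal X,\mathbb Q_p)$. The logarithms on the factors give coordinates $s$ and $s_{i,v}$ on $\mathfrak t$. A subspace $\mathfrak a\subset\mathfrak t$ corresponds to a torsion-free quotient $\mathcal X_{\mathfrak a}$ of $\mathcal X$. Let $\mathbb J_{\mathfrak a}$ be the component through $x_0$ of the base change of $(\mathbb I_1\hat\otimes\mathbb I_2\hat\otimes\mathbb I_3)[[\Gamma]]$ to $\mathcal O[[\mathcal X_{\mathfrak a}]]$.

By étaleness, $\mathbb J_{\mathfrak a}$ is finite and torsion-free over $\mathcal O[[\mathcal X_{\mathfrak a}]]$. It embeds in the ring $R_{\mathfrak a}$ of formal power series on $\mathfrak a$ over $\overline{\mathbb Q}_p$. Its points above finite-order characters are Zariski dense, and we call them *classical*. For a character $\theta$ of $F_v^\times$ with values in $1+\mathfrak m\subset R_{\mathfrak a}$, write $\partial\theta$ for its linear term.

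**Lemma 4.2** (cf. [GS]). *Suppose that $\pi_{i,v}$ is special, and put $\lambda_i=\ell-\mathcal L_{i,v}\,o$. Then $\partial\kappa_{i,v}=s_{i,v}\lambda_i$. Moreover $\kappa_{i,v}=1$ on the subspace $s_{i,v}=0$.*

*Proof.* Suppose that $\kappa_{i,v}\equiv1$ modulo $\mathfrak m^n$. The extension class of Theorem 4.1 lifts from $R_{\mathfrak a}/\mathfrak m^n$ to $R_{\mathfrak a}/\mathfrak m^{n+1}$. The obstruction to such a lift is the cup product of $Q_i$ with the homomorphism $2(\kappa_{i,v}-1):F_v^\times\to\mathfrak m^n/\mathfrak m^{n+1}$. By local duality, this homomorphism therefore kills $Q_i$.

For $n=1$ this gives the first claim. Where $s_{i,v}=0$, the homomorphism is a multiple of $o$, and so it is zero. The second claim follows by induction on $n$. ∎

### 4.2. Projection to the family

For an automorphic form $\Phi$, let $W_\Phi$ be its $\psi$-Whittaker function.

**Lemma 4.3.** *Let $y^0$ be a finite idèle, trivial at $p$. There are $d_i\in\mathbb I_i$ with $d_i(x_0)\ne0$, finitely many finite idèles $y$ integral at $p$, and $c_y\in\mathbb I_i[1/d_i]$ with the following property. If $P$ lies above $\kappa$, $d_i(P)\neq0$, and $\Phi\in M_i(\kappa)$ is ordinary with $\pi_{i,P}^\vee$-component $\Phi_P$, then*
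$$W_{\Phi_P}(a(y^0))=\sum_yc_y(P)\,W_\Phi(a(y)).$$

*Proof.* Hecke operators act on the values $W_\Phi(a(y))$ by finite formulae independent of $\kappa$. So it suffices to write $\Phi\mapsto\Phi_P$ as a polynomial in Hecke operators over $\mathbb I_i[1/d_i]$. By étaleness, for suitable $d_i$ the map $\mathbb T_i\otimes_{\mathcal O[[\Delta]]}\mathbb I_i[1/d_i]\to\mathbb I_i[1/d_i]$ is given by an idempotent. This treats cusp forms.

Eisenstein series occur only in parallel weight. For an ordinary one, the two inducing characters have conductor dividing the tame level away from $p$. Their infinity types, up to signs, and their restrictions to the units at $p$ are determined by the weight and $\kappa$.

Choose a prime $\mathfrak l=(l)$ of large norm, with $l$ totally positive and congruent to $1$ modulo the tame level. Then $T_{\mathfrak l}$ acts on all ordinary Eisenstein series through a single element $g\in\mathcal O[[\Delta]]$. By temperedness, the complex absolute value of $g(x_0)$ exceeds that of the eigenvalue of $T_{\mathfrak l}$ at $x_0$. We may therefore precompose with $T_{\mathfrak l}-g$ and divide by its image in $\mathbb I_i$. ∎

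## 5. The $p$-adic $L$-functions

In this section we apply Hida's $p$-adic Rankin method to Garrett's integral, as in [HY], allowing any of the sections of Definition 3.3 at each $v\mid p$.

### 5.1. Test data

Let $\Sigma$ be a finite set of finite places prime to $p$. We require it to contain all such places which divide $2$, or at which $F$ or $\pi$ ramifies. Put
$$u^\pm_{i,v}=\pm s+s_{i',v}+s_{i'',v}-s_{i,v}.$$
For $i\in C_v^\pm$, the character $\theta^\pm_{i,v}$ of the family is unramified on the subspace $u^\pm_{i,v}=0$.

Fix $\mathfrak a\subset\mathfrak t$. At a classical point $P$ of $\mathbb J_{\mathfrak a}$, with $\Gamma$-component $\chi$, we choose $f=\otimes f_v$ as follows.

- At real places, use Lemma 3.7.
- At $v\in\Sigma$, use a section from Lemma 3.6 for $\pi_v$. The elements $y$ given there define $y^0\in(\mathbb A_f^\times)^3$.
- At other $v\nmid p$, use the normalised spherical section of §3.2. Then $W_T(f_v)$ is a polynomial over $\mathbb Z$ in $\omega\chi^2(\varpi)q^{-2}$. It is $0$ for non-integral $T$ and $1$ for unimodular $T$ [Sh, §13].
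- At $v\mid p$, use $f_J^\pm$ for $\pi_P$, where $J\subset C_v^\pm$ and $u^\pm_{i,v}$ vanishes on $\mathfrak a$ for $i\in J$. If $v$ has type (II) and $s$ vanishes on $\mathfrak a$, we also allow $f_J^0$.

We require that, at some finite place $v_0$, the section is $f_\phi$ with $\phi$ supported on non-singular matrices.

**Proposition 5.1.** *There is an element $\mathbb L(f)\in\mathbb J_{\mathfrak a}[1/d]\subset R_{\mathfrak a}$, where $d=pd_1d_2d_3$, such that*
$$\mathbb L(f)(P)=c(P)\prod_{v\mid p}Z(f_v)$$
*at all classical points with $d(P)\ne0$. The number $c(P)$ is independent of the sections at $p$. At the points with $\pi_P=\pi$ we have*
$$c(P)=c_0\,L^{(p)}(V\otimes\chi,0)\prod_{v\in\Sigma}Z_v^*(\chi),$$
*with $c_0\ne0$ independent of $\chi$.*

*Proof.* **Step 1: the Eisenstein series.** The Siegel Eisenstein series $E$ attached to $f$ is regular, since the inducing character is unitary. Its restriction to $H$ is holomorphic by Lemma 3.7(1). If $g_{v_0}$ lies in the Siegel parabolic, then only the big cell contributes to $E(g)$, and the singular Fourier coefficients vanish. This holds in the region of convergence, and hence everywhere by continuation. So for diagonal $h\in H(\mathbb A)$, positive at infinity,
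$$E(n(X)h)=\sum_{T\gg0}\prod_vW_T(h_vf_v)\,\psi(\operatorname{tr}TX).\tag{5.1}$$

**Step 2: passage to $\mathcal G$.** The group $(\mathcal Z\cap H)(\mathbb A)$ acts on $f$ by the central character of $\pi^\vee$. So $E$ extends to $H'=\mathcal Z(\mathbb A)H(\mathbb A)$ with this central character.

Let $U\subset\mathcal G(\mathbb A_f)$ be the following compact open subgroup. It is maximal outside $\Sigma$ and $p$. At $v\in\Sigma$ it is a principal congruence subgroup which lies in $H'_v$ and fixes $f_v$. At $p$ it consists of the integral triples which are upper triangular modulo a high power of $p$. The character $\rho$ attached to $\pi_P$ extends to $U$, and $E$ transforms by $\rho$ under $U\cap H'$.

Extend $E$ to the open subgroup $H'U$ by $E(hu)=\rho(u)E(h)$, and then to $\mathcal G(\mathbb A)$ by zero. Put
$$\Phi(g)=\sum_{\gamma\in\mathcal Z(F)H(F)\backslash\mathcal G(F)}E(\gamma g).$$
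The index set is $(F^\times/F^{\times2})^2$. The $\gamma$ with $\gamma g\in H'U$ lie in one coset of a finite subgroup, by the unit theorem and finiteness of the class number. Thus $\Phi\in\bigotimes_iM_i(\kappa_i)$.

Unfolding the sum, the pairing of $\Phi$ with a cusp form of type $(U,\rho^{-1})$ is its period against $E$ over $H$, times a non-zero constant depending only on $\det U$. By §3.2 and Lemma 3.7(3), the $\pi_P^\vee$-component of $\Phi$ is therefore a constant times the partial $L$-value times a pure tensor. The factor of this tensor at $v\in\Sigma$ is $\operatorname{pr}f_v$. The factor at $v\mid p$ is the $(U_v,\rho)$-projection of $\operatorname{pr}f_v$. Since $U_v=B(O)(U_v\cap H)$, this projection does not change the value of $j$.

At $v\mid p$, the ordinary vectors of type $\rho$ form a line, on which $u\mapsto W_u(1)$ is non-zero. The functional $j$ is an eigenfunctional for the normalised $U_v$ with unit eigenvalue, so it factors through the projection to this line. It follows that the Whittaker function at $a(y^0)$ of the ordinary $\pi_P^\vee$-component of $\Phi$ equals $c(P)\prod_{v\mid p}Z(f_v)$, with $c(P)$ as in the statement.

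**Step 3: interpolation.** By Lemma 4.3, it remains to show that, for fixed $y$ integral at $p$, the numbers $W_{\Phi^{\mathrm{ord}}}(a(y))$ are interpolated by an element of $\mathcal O[[\mathcal X_{\mathfrak a}]][1/p]$.

Put $n=\sum_{i,\tau}n_{i\tau}$. Let $\mathbf U$ be the product of the three normalised $U_p$-operators, and let $p_p$ be the idèle equal to $p$ above $p$ and to $1$ elsewhere. Then
$$W_{\mathbf U^r\Phi}(a(y))=p^{rn}\,|p_p|^{-3r}\,W_\Phi(a(y)a(p_p^r)).$$
Represent each contributing $\gamma$ by $a(\xi)$, with $\xi\in(F^\times)^3$ totally positive. Write $a(\xi y)=zhu$, with $z\in\mathcal Z(\mathbb A)$, and with $h\in H(\mathbb A)$ and $u\in U$ diagonal. These choices are independent of $P$. They also serve for all $r$, since $a(p_p^r)\in H(\mathbb A)$. By (5.1), $\gamma$ contributes a fixed constant times
$$p^{rn}|p_p|^{-3r}\rho(u)\sum_{T\gg0,\ t=\xi^{-1}}\ \prod_vW_T\big((h\,a(p_p^r))_vf_v\big).$$
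The non-zero terms have $p^rT$ in a fixed lattice, so the sum is finite.

Now apply (3.1). It produces a factor $|p_p|^{3r}$, which cancels $|p_p|^{-3r}$. The factor $p^{rn}$ clears the denominators of the archimedean polynomials, whose total degree is $n$. At finite places the Fourier coefficients are built from values of $\chi$ and $\kappa_{i,v}$, fixed Schwartz functions and characters, the spherical polynomials, and the integers $\operatorname{sgn}(T)$ and $\operatorname{ord}D(T)$.

Hence $W_{\mathbf U^r\Phi}(a(y))$ is interpolated by an element of $p^{-N}\mathcal O[[\mathcal X_{\mathfrak a}]]$, with $N$ independent of $r$. This module is compact, and $\Phi^{\mathrm{ord}}=\lim\mathbf U^{r!}\Phi$. Any limit point of the sequence indexed by $r!$ is the required element. ∎

### 5.2. Proof of Theorem A, part (1)

Take $\mathfrak a$ to be the $s$-axis, so that $\mathbb J_{\mathfrak a}[1/d]=\mathcal O[[\Gamma]][1/p]$. Use $f_\varnothing^+$ at every $v\mid p$. Any of these places can serve as $v_0$.

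For $v\in\Sigma$, the class $[\varpi_v]\in\Gamma$ is non-trivial. Substituting it for $\chi(\varpi_v)$ in $Z_v^*$ gives a non-zero element of $\operatorname{Frac}\mathcal O[[\Gamma]]$. Put
$$L_p(V)=\frac{\mathbb L(f)}{\Omega\,c_0\prod_{v\mid p}c_v\prod_{v\in\Sigma}Z_v^*}.\tag{5.2}$$
By Propositions 3.5 and 5.1, this has the required value at each $\chi$ where the $Z_v^*$ are finite and non-zero. This excludes only finitely many $\chi$. By Weierstrass preparation, $L_p(V)$ is therefore independent of the test data.

Given any point of $\operatorname{Spec}\mathcal O[[\Gamma]][1/p]$, Lemma 3.6 provides test data for which all the $Z_v^*$ are finite and non-zero at that point. Hence $L_p(V)$ has no poles, and it has the required value at every $\chi$. ∎

## 6. An abstract leading term formula

In this section we show that the leading terms of a system of improved functions are the values of a single multilinear form.

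Let $\mathfrak a$ be a finite-dimensional vector space and $C$ a finite set. For $c\in C$, let $U_c$ be a plane with basis $\ell,o$, and let
$$\partial_c=u_c\,\ell+\varphi_c\,o:\mathfrak a\to U_c$$
be a linear map. Assume that the forms $u_c$ are linearly independent. For $J\subset C$, let $\mathfrak a_J$ be the subspace on which $u_c=0$ for all $c\in J$. For $\xi\in\mathfrak a_J$, put
$$Y_J(\xi)=\bigotimes_{c\in J}o\otimes\bigotimes_{c\notin J}\partial_c(\xi)\ \in\ \bigotimes_{c\in C}U_c.$$

**Lemma 6.1.** *For each $J$, choose $\xi_J\in\mathfrak a_J$ with $u_c(\xi_J)=1$ for $c\notin J$. Then the $Y_J(\xi_J)$ form a basis.*

*Proof.* They are unitriangular with respect to the basis $\bigotimes_{J}o\otimes\bigotimes_{C\setminus J}\ell$. ∎

**Proposition 6.2.** *Suppose we are given $\mathbb L_J\in R_{\mathfrak a_J}$ for all $J\subset C$. Suppose that, for $c\notin J$, the restriction of $\mathbb L_J$ to $\mathfrak a_{J\cup c}$ is $g\,\mathbb L_{J\cup c}$ for some $g\equiv\varphi_c\pmod{\mathfrak m^2}$. Then there is a unique linear form $\alpha$ on $\bigotimes_cU_c$ such that*
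$$\mathbb L_J\equiv\alpha(Y_J)\pmod{\mathfrak m^{|C\setminus J|+1}}\qquad\text{for all }J.$$
*It is determined by the restriction of the $\mathbb L_J$ to any subspace on which the $u_c$ remain independent.*

*Proof.* Uniqueness and the last assertion follow from Lemma 6.1. For existence, we need constants $\alpha_K$ such that $\mathbb L_J$ is congruent to
$$P_J=\sum_{K\supset J}\alpha_K\prod_{c\in K\setminus J}\varphi_c\prod_{c\notin K}u_c.$$
We define them by descending induction. Suppose the congruence holds for all sets strictly containing $J$. Let $\mathbb D$ be $\mathbb L_J$ minus the terms of $P_J$ with $K\ne J$.

For $c\notin J$, the sum of those terms restricts to $\varphi_cP_{J\cup c}$ on $u_c=0$. So the homogeneous parts of $\mathbb D$ of degree at most $|C\setminus J|$ are divisible by each such $u_c$, and hence by their product. They therefore vanish, apart from a multiple of $\prod_{c\notin J}u_c$. Its coefficient defines $\alpha_J$. ∎

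## 7. The exceptional zero formula

We now combine §6 with the local relations of Proposition 3.4.

### 7.1. The forms $\alpha^+$ and $\alpha^-$

Enlarge $\Sigma$ to contain a place $v_0$ at which $\pi$ is unramified. Choose the data of Lemma 3.6 with $z_0=1$ at each $v\in\Sigma$, and with non-singular support at $v_0$. Proposition 5.1 then applies to every choice of sections at $p$.

Classical points are dense, and $c(P)$ does not depend on these sections. So each relation of Proposition 3.4 gives the same relation between the functions $\mathbb L$, on any subspace where its hypotheses hold.

Let $C=\bigsqcup_{v\mid p}C_v^+$, so that $|C|=e$. For $i\in C_v^\pm$ we have
$$\partial\theta_{i,v}^\pm=\pm s\,\ell+\zeta_i,\qquad\zeta_i=\partial\kappa_{i',v}+\partial\kappa_{i'',v}-\partial\kappa_{i,v}.$$
This is a combination of $\ell$ and $o$, in which the coefficient of $\ell$ is $u_{i,v}^\pm$. For any choice of one sign at each place, these forms are linearly independent, even on the subspace $s=0$.

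By Proposition 3.4(1), the functions $\mathbb L_J$ obtained from the sections $f^+_{J\cap C_v^+}$ satisfy the hypotheses of Proposition 6.2. Let $\alpha^+$ be the resulting form.

Fix an exceptional place $v$, and put $C'=C\setminus C_v^+$. Using minus sections at $v$ and plus sections elsewhere, we get in the same way a form $\alpha^-$, with index set $C_v^-\sqcup C'$.

**Theorem 7.1.** *For all $Y\in\bigotimes_{c\in C'}U_c$, we have*
$$\alpha^+(\ell^{\otimes e_v}\otimes Y)=\mathcal L_v\cdot\alpha^+(o^{\otimes e_v}\otimes Y).$$

### 7.2. Proof of Theorem 7.1

Write $s_i=s_{i,v}$. A relation at $v$ holds with any subset $J'\subset C'$ at the other places. For given $s,s_1,s_2,s_3$, we can choose the remaining coordinates so that $u_c=0$ on $J'$ and $u_c=1$ on $C'\setminus J'$. Taking leading terms gives an identity for one tensor $Y$. By Lemma 6.1, these tensors form a basis as $J'$ varies.

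Consequently, an identity obtained in this way holds for all $Y$, provided that its arguments at $v$ depend only on $s,s_1,s_2,s_3$. We use this repeatedly, and omit $Y$ and $J'$ from the notation.

**Type (I).** On $s=s_1=s_2=s_3=0$, Lemma 4.2 and (2.1) give $\theta_2^+\theta_3^-=1$. So Proposition 3.4(5) gives
$$\alpha^+(o)=-\alpha^-(o).$$

Now take $s_2=s_3=0$. Then $\partial\kappa_{3,v}-\partial\kappa_{2,v}=t\,o$, where $t$ may depend on the coordinates at other places. Proposition 3.4(2) gives
$$\alpha^+(s\ell+s_1\lambda_1+to)=\alpha^-(-s\ell+s_1\lambda_1-to).$$
The terms in $t$ cancel. Hence $\alpha^+(\ell)=-\alpha^-(\ell)$, so that $\alpha^-=-\alpha^+$. We also get $\alpha^+(\lambda_1)=\alpha^-(\lambda_1)$. It follows that $\alpha^+(\lambda_1)=0$, as required.

**Type (II).** By Proposition 3.4(3), the plus and minus systems agree on $s=0$. So $\alpha^+=\alpha^-$, and we call this form $\alpha$.

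Apply Proposition 6.2, with index set $C'$, to the functions $\mathbb L(f_2^0)$ on $s=u_2^+=0$, and call the resulting form $\alpha^0$. The proposition also applies to the functions $\mathbb L(f^0_{23})$, which therefore vanish to order at least $|C'\setminus J'|$. Proposition 3.4(4) gives
$$\begin{aligned}\mathbb L(f_2^0)&=(1-\theta_3(\varpi)^{-1})\,\mathbb L(f_{23}^0)-\theta_3(\varpi)^{-1}\,\mathbb L(f_{23}^+)&&\text{on }s=u_2^+=u_3^+=0,\\ \mathbb L(f_2^+)&=(\theta_2(\varpi)-1)\,\mathbb L(f_2^0)&&\text{on }s=u_2^+=0.\end{aligned}$$
In the first line, the first term on the right has higher order. Hence $\alpha^0=-\alpha(o,o)$.

In the second line, $\zeta_2$ is a multiple of $o$, and we obtain $\alpha(o,\zeta_3)=-\alpha(o,\zeta_2)$. Now $\zeta_2+\zeta_3=2s_1\lambda_1$, and we may take $(s_1,s_2,s_3)=(1,1,0)$. Exchanging the indices $2$ and $3$ as well, we find
$$\alpha(o,\lambda_1)=\alpha(\lambda_1,o)=0.\tag{7.1}$$
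In particular $\alpha(o,\ell)=\alpha(\ell,o)$.

Finally, take $s=s_1=1$ and $s_2=s_3=0$ in Proposition 3.4(2). With $t$ as before,
$$\alpha(\ell+\lambda_1+to,\ \ell+\lambda_1-to)=\alpha(-\ell+\lambda_1+to,\ -\ell+\lambda_1-to).$$
The terms in $t$ again cancel, leaving $\alpha(\ell,\lambda_1)+\alpha(\lambda_1,\ell)=0$. By (7.1), this says that $\alpha(\lambda_1,\lambda_1)=0$. Writing $\ell=\lambda_1+\mathcal L_{1,v}o$ now gives $\alpha(\ell,\ell)=\mathcal L_{1,v}^2\,\alpha(o,o)$.

**Type (III).** By Lemma 4.2, $\zeta_i=s_{i'}\lambda_{i'}+s_{i''}\lambda_{i''}-s_i\lambda_i$. Put $\beta=\alpha^+-\alpha^-$. Take $s_1=s_2=s_3=0$, so that all the $\kappa_{i,v}$ are trivial. Proposition 3.4(2) with $s=1$, and Proposition 3.4(5) with $s=0$, give
$$\beta(\ell,\ell,\ell)=2\alpha^+(\ell,\ell,\ell),\qquad\beta(o,o,o)=2\alpha^+(o,o,o).\tag{7.2}$$

For $J\subsetneq\{1,2,3\}$, take $s=0$ and choose the $s_i$ so that $u_i^+$ is $0$ for $i\in J$ and $1$ otherwise. Put $X_J=\bigotimes_{i\in J}o\otimes\bigotimes_{i\notin J}\zeta_i$. By Proposition 3.4(3), $\beta(X_J)=0$. By Lemma 6.1, the seven $X_J$ together with $o\otimes o\otimes o$ form a basis.

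We compare $\beta$ with Greenberg's determinant. For $\sigma_1,\sigma_2,\sigma_3$ in the span of $\ell$ and $o$, put
$$\Delta(\sigma_1,\sigma_2,\sigma_3)=\det\begin{pmatrix}0&\sigma_1(Q_3)&\sigma_1(Q_2)\\ \sigma_2(Q_3)&0&\sigma_2(Q_1)\\ \sigma_3(Q_2)&\sigma_3(Q_1)&0\end{pmatrix}.$$

*Claim.* $\Delta(X_J)=0$ for all $J\subsetneq\{1,2,3\}$.

*Proof of claim.* Let $A$ be the matrix for $(\zeta_1,\zeta_2,\zeta_3)$. It is skew-symmetric, since
$$(\zeta_i+\zeta_{i'})(Q_{i''})=2s_{i''}\lambda_{i''}(Q_{i''})=0.$$
This settles $J=\varnothing$. For $i\in J$, $\zeta_i$ is a multiple of $o$, so the two off-diagonal entries in row $i$ are equal. If $J=\{1\}$, then $A_{21}=A_{31}$, and
$$\Delta(X_J)=A_{23}A_{31}+A_{21}A_{32}=0.$$
If $J=\{1,2\}$, then
$$\Delta(X_J)=A_{31}+A_{32}=-A_{12}-A_{21}=0.$$
The other cases follow by symmetry, which proves the claim.

Since $\Delta(o,o,o)=2$, we conclude that $\beta=\frac12\beta(o,o,o)\,\Delta$. As $\Delta(\ell,\ell,\ell)=2\mathcal L_{1,v}\mathcal L_{2,v}\mathcal L_{3,v}$, the theorem follows from (7.2). ∎

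### 7.3. Proof of Theorem A, part (2)

On the $s$-axis, every $\partial\theta^+_{i,v}$ equals $s\ell$. Applying Theorem 7.1 at each exceptional place in turn, we get
$$\mathbb L_\varnothing(s)\equiv\alpha^+(\ell^{\otimes e})\,s^e=\mathcal L(V)\,\alpha^+(o^{\otimes e})\,s^e=\mathcal L(V)\,\mathbb L_C(0)\,s^e\pmod{s^{e+1}}.$$

Apply Propositions 3.4(1) and 3.5 with $\chi=|\cdot|^z$, and let $z\to0$ along the imaginary axis. This gives
$$Z(f^+_{C_v^+})=c_v\lim_{z\to0}\frac{\mathcal E_v(1,z)}{(1-q_v^z)^{e_v}}.$$
Hence, by Proposition 5.1,
$$\mathbb L_C(0)=c_0\prod_{v\mid p}c_v\prod_{v\in\Sigma}Z_v^*(1)\cdot\mathcal E^*\cdot L^{(p)}(V,0).$$
The $Z_v^*$ are finite and non-zero at $s=0$. Dividing by the denominator of (5.2) gives the formula of Conjecture 1.2(2). ∎
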